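\documentclass{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[margin=1.3in]{geometry}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Site recurrence and density decay for annihilating meteors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Launch balls from the points of a Poisson process in $\R^d$, at unit speed in independent uniform directions, and remove any two that touch. We prove that the origin is almost surely hit infinitely often, in every dimension and at every initial density. This is the meteor conjecture of Benjamini, Foxall, Gurel-Gurevich, Junge and Kesten. For $d\geq 3$, again at every initial density, we prove that the density decays like $1/t$ with the constant predicted by the Boltzmann equation, and that the number of hits grows like an explicit multiple of $\log t$.
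\end{abstract}

\maketitle

\section{Introduction}

The \emph{meteor model} starts with a ball of diameter $1$, called a meteor, at each point of a Poisson process of intensity $\lambda$ in $\R^d$. Each meteor is given an independent uniform direction and travels in a straight line at unit speed. Two meteors that touch are both removed. Meteors that overlap at the start are removed in pairs, closest pairs first (Remark~\ref{rem:conv} treats another convention). After rescaling space and time, balls of radius $\epsilon$ at unit intensity correspond to $\lambda=(2\epsilon)^d$.

Call a meteor a \emph{visitor} if it covers the origin at some time $t\ge0$ while it is alive. Say that the model is \emph{site recurrent} if there are almost surely infinitely many visitors. Benjamini, Foxall, Gurel-Gurevich, Junge and Kesten conjectured that this always holds \cite[Question (c) and Section 3]{BFGJK}. Our main result proves their conjecture.

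\begin{thm}\label{thm:rec}
The meteor model is site recurrent for every $d\geq 1$ and every $\lambda>0$.
\end{thm}

Let $p_t$ be the probability that a given meteor is alive at time $t$, so that the density at time $t$ is $\lambda p_t$. Let $m_d=\E|v-v'|$ for independent uniform unit vectors $v,v'$. Let $\alpha$ be the volume of a ball of diameter $1$ in $\R^{d-1}$, and put $\kappa=2^{d-1}m_d\alpha$. If meteors about to collide were independent, $p_t$ would solve the Boltzmann equation $p_t'=-\lambda\kappa p_t^2$. We show that this gives the right asymptotics above two dimensions, however dense the initial state.

\begin{thm}\label{thm:density}
For every $d\geq 3$ and every $\lambda>0$,
$$\lambda p_t=\frac{1+O(t^{-\gamma})}{\kappa t}\qquad\text{as } t\to\infty,$$
where $\gamma=1/4000$.
\end{thm}

For balls of radius $\epsilon$ in $\R^3$, the density is thus asymptotic to $3/(16\pi\epsilon^2t)$. We have not tried to optimize $\gamma$. A consequence is a law of large numbers for the visitors, with a constant that depends only on the dimension.

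\begin{cor}\label{cor:lln}
Let $d\geq3$ and let $V_t$ be the number of visitors up to time $t$. Then
$$\frac{V_t}{\log t}\longrightarrow \frac{1}{2^{d-1}m_d}\qquad\text{in } L^1.$$
For $d=3$ the limit is $3/16$.
\end{cor}

In the plane we prove recurrence but not the decay law. There we obtain only $\int_0^\infty p_t\,dt=\infty$ and $p_t\leq t^{-1/2+o(1)}$.

\subsection*{History}
The meteor model was posed in \cite{BFGJK} as a less random relative of coalescing random walk. That paper proves site recurrence for coalescing walks on bounded degree graphs, and \cite{FHJ} treats unimodular graphs. The proofs rest on monotonicity and on duality with the voter model, and meteors have neither. For coalescing walks on $\mathbb Z^d$, the analogue of Theorem~\ref{thm:density} is due to Bramson and Griffeath \cite{BG}. Van den Berg and Kesten \cite{BK} later justified the rate equation directly, by stepping back in time and applying a variance estimate. We follow that outline in Section~\ref{sec:density}.

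In physics such systems are called ballistic annihilation. Elskens and Frisch \cite{EF} solved the two-velocity model on the line, where the density decays like $t^{-1/2}$. The case $d=1$ of Theorem~\ref{thm:rec} is an easy consequence of their random walk description. Most rigorous work since then has also been one-dimensional; see \cite{HST}. For $d\geq2$, Piasecki, Trizac and Droz \cite{PTD} argued that the Boltzmann equation becomes exact at large times, and the resulting prediction for a single speed is in \cite{CDPTW}. Matthies and Theil \cite{MT} derived the equation in the Boltzmann--Grad limit, where the volume fraction tends to zero. We know of no published proof of recurrence, or of the decay law at fixed density, in any dimension $d\geq2$.

Three of our tools come from elsewhere. Deleting matched pairs is a device from the theory of stable matchings \cite{HPPS,HS}. Counting monotone chains to localize a greedy rule goes back at least to \cite{HM}. Following the single discrepancy created by an extra particle is standard for annihilating systems; see \cite{CRS}.

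\subsection*{Overview}
Deleting pairs shows that $\int p_t\,dt=\infty$, so the expected number of visitors is infinite. Without monotonicity this does not give recurrence, because the visitors might come in rare large groups. We exclude this by noting that meteors starting at distance $r$ are essentially independent up to a time of order $r$. In the plane the resulting second moment bound loses a logarithm at each scale. We recover the loss by adding many scales, with weights taken from the unknown function $p_t$. Averaging along the path of a visitor then replaces the 0-1 law.

For Theorem~\ref{thm:density} we bound the covariance between the survival of a meteor and the survival of those heading towards it. An extra meteor changes the evolution only along one polygonal path. Mass transport then shows that the total influence on the first survival event is at most $1$. Geometry shows that the path meets very few of the incoming trajectories. Neither fact requires $\lambda$ to be small.

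\subsection*{Further Questions}
\begin{enumerate}[label=(\alph*)]
\item Does Theorem~\ref{thm:density} hold for $d=2$? Our covariance bound discards signs, and in the plane it seems necessary to use cancellation.
\item What happens when the speeds are random? We use repeatedly that isometries act transitively on the states of a meteor.
\item For $d\geq3$, do the logarithms of the visit times approach a Poisson process?
\end{enumerate}

\subsection*{Outline}
Section~\ref{sec:rec} constructs the process and proves Theorem~\ref{thm:rec}. Section~\ref{sec:density} proves Theorem~\ref{thm:density} and Corollary~\ref{cor:lln}.

\section{Site recurrence for the meteor model}\label{sec:rec}

We identify a meteor with its starting point and velocity, and write $z=(x,v)$, $z'=(x',v')$, $y=(x_y,v_y)$ and so on. Its center at time $t\geq0$ is $z(t)=x+tv$. Let $\sigma$ be the uniform probability measure on the unit sphere and let $\mu=\lambda\,dx\,\sigma(dv)$. The initial state is a Poisson process $\omega$ of intensity $\mu$, and $\omega+z$ is $\omega$ with $z$ added. Expected counts are computed throughout with the Mecke formula \cite[Theorem 4.4]{LP}: for $f\geq0$,
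$$\E\sum_{z_1,\dots,z_n\in\omega\text{ distinct}}f(z_1,\dots,z_n,\omega)=\int\E f(z_1,\dots,z_n,\omega+z_1+\dots+z_n)\,d\mu^n.$$
Positive constants $c,C$ may change from line to line and may depend on $d$ and $\lambda$.

\subsection{Chains and locality}
Define the \emph{contact time} of two meteors by
$$\tau(z,z')=\begin{cases}|x-x'|-1&\text{if }|x-x'|\leq1,\\ \inf\{t>0\colon|z(t)-z'(t)|=1\}&\text{otherwise.}\end{cases}$$
Times in $[-1,0]$ serve to order the initial overlaps. A finite system evolves by going through the pairs in order of contact time and removing a pair if both members are still alive.

Given $z$, $v'$ and an interval $I\subset(0,\infty)$, the set of $x'$ with $\tau(z,z')\in I$ has volume $2^{d-1}\alpha|v-v'||I|$. So the image of $\mu$ under $\tau(z,\cdot)$, restricted to $[-1,\infty)$, is a measure $\nu$ equal to $\lambda\kappa\,dt$ on $(0,\infty)$. It has no atoms, is finite on $[-1,0]$, and does not depend on $z$. In particular, finite contact times are almost surely distinct.

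Define the \emph{free set}
\begin{equation}\label{eq:free}
F_t(\omega)=\{z\colon\text{no $y\in\omega$ with $\tau(z,y)\leq t$ is alive in $\omega$ just before }\tau(z,y)\}.
\end{equation}
A meteor affects nothing until it dies. Hence $z$ is alive at time $t$ in $\omega+z$ if and only if $z\in F_t(\omega)$.

A \emph{$t$-chain} of length $k$ from $z$ is a sequence of distinct meteors $z=z_0,z_1,\dots,z_k$, with $z_1,\dots,z_k\in\omega$, such that the times $\tau(z_{i-1},z_i)$ are monotone and at most $t$. Following the chain in order of time shows that $z_k$ starts within distance $2t+k$ of $x$. The expected number of such chains is at most $2\nu([-1,t])^k/k!$. So there is a constant $b\geq1$ such that
\begin{equation}\label{eq:chain}
\P(\text{there is a $t$-chain of length $k$ from $z$})\leq e^{-k}\qquad\text{for }k\geq k_t:=\lceil b(1+t)\rceil.
\end{equation}

Iterating \eqref{eq:free} shows that the fate of $z$ up to time $t$ is determined by the decreasing $t$-chains from $z$. By \eqref{eq:chain}, this fate stabilizes when we restrict $\omega$ to larger and larger balls. This defines the infinite system, and lets us carry statements about finite systems over to it. By symmetry, $p_t=\P(z\in F_t)$ for every $z$. Put
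$$q_t=p_t+e^{-t},\qquad a=b+3,\qquad g_t(r)=\min\{q_t,\,q_{r/(5a)}^2\}.$$

\begin{lemma}\label{lem:local}
For every $z$ and $t\geq0$ there is an event $A_t(z)$ with the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item It depends only on the meteors starting within distance $a(1+t)$ of $x$, and it has probability at most $q_t$.
\item It occurs if $z\in F_t(\omega')$ for some $\omega'$ that agrees with $\omega$ within that distance.
\end{enumerate}
Consequently,
\begin{equation}\label{eq:pair}
\P(z,z'\in F_t)\leq Cg_t(|x-x'|)\qquad\text{whenever }|x-x'|\leq5at.
\end{equation}
\end{lemma}

\begin{proof}
Let $A_t(z)$ be the event that $z\in F_t$ or there is a $t$-chain of length $k_t$ from $z$. Chains of length at most $k_t$ use only meteors starting within distance $2t+k_t\leq a(1+t)$ of $x$. If there is none of length $k_t$, then the $t$-chains from $z$ are the same in $\omega$ and $\omega'$, and so is the fate of $z$. With \eqref{eq:chain} this proves (i) and (ii).

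Let $r=|x-x'|$ and $s=r/(5a)\leq t$. If $r\geq4a$ then $2a(1+s)<r$, so $A_s(z)$ and $A_s(z')$ are independent and $\P(z,z'\in F_t)\leq q_s^2$. If $r<4a$ then $q_s\geq e^{-1}$, and the same bound holds up to a constant. The bound by $q_t$ is trivial.
\end{proof}

\subsection{Infinite expected lifetime}
Removing from $\omega$ two meteors that annihilate each other, or one meteor that never dies, does not change the fate of any other meteor. We combine this with the following standard fact.

\begin{lemma}\label{lem:delete}
Let $B$ be an event. If with positive probability $\omega$ can be brought into $B$ by removing finitely many meteors, then $\P(B)>0$.
\end{lemma}

\begin{proof}
If $\P(B)=0$, the expected number of $n$-tuples whose removal brings $\omega$ into $B$ is $\int\P(B)\,d\mu^n=0$ for every $n$.
\end{proof}

\begin{prop}\label{prop:infinite}
In every dimension, $\int_0^\infty p_t\,dt=\infty$.
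\end{prop}

\begin{proof}
Suppose not, and fix $z$. Consider the meteors $y\in\omega$ with $\tau(z,y)<\infty$ that are alive in $\omega$ just before $\tau(z,y)$. Their expected number is at most $\nu([-1,0])+\lambda\kappa\int p_t\,dt<\infty$. Remove them and their annihilation partners. In the remaining configuration $z\in F_t$ for all $t$. Lemma~\ref{lem:delete} gives $\inf_tp_t>0$, a contradiction.
\end{proof}

\subsection{Counting collisions and visitors}
In this subsection $d\geq2$. The quantity
$$G(t)=t^{2-d}\int_0^{3t}r^{d-1}g_t(r)\,dr$$
will control both the collision rate and the clustering of visitors.

\begin{lemma}\label{lem:rate}
For every $z$ and $0\leq s<s'$,
\begin{equation}\label{eq:rate}
p_s-p_{s'}=\int_{\{z'\colon s<\tau(z,z')\leq s'\}}\P\big(z,z'\in F_{\tau(z,z')}\big)\,\mu(dz').
\end{equation}
Thus $p$ is Lipschitz. For $0<\theta\leq2$ and almost every $t\geq1$, the meteors with $|v-v'|\leq\theta$ contribute at most
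\begin{equation}\label{eq:angle}
Ct^{-d}\int_0^{\theta t}r^{d-1}g_t(r)\,dr
\end{equation}
to $-p_t'$. In particular, $-p_t'\leq CG(t)/t^2$.
\end{lemma}

\begin{proof}
In $\omega+z+z'$, the two added meteors annihilate each other exactly when neither is touched earlier by a meteor that is alive in $\omega$. So \eqref{eq:rate} follows from the Mecke formula.

Suppose $\tau(z,z')=t$ and put $w=|v-v'|$. The meteors are approaching each other at contact, so $wt\leq|x-x'|\leq2t+1$. By \eqref{eq:pair}, the contribution in question is at most $C\int_{w\leq\theta}w\,g_t(wt)\,\sigma(dv')$. The range $u/2<w\leq u$ has $\sigma$-measure at most $Cu^{d-1}$, so it contributes at most
$$Cu^dg_t(ut/2)\leq Ct^{-d}\int_{ut/4}^{ut/2}r^{d-1}g_t(r)\,dr.$$
Sum over $u=\theta,\theta/2,\theta/4,\dots$.
\end{proof}

Let $h(z)=\inf\{s\geq0\colon|z(s)|\leq1/2\}$, so that a visitor is a meteor alive at time $h(z)<\infty$. For a bounded interval $I\subset(0,\infty)$, let $N(I,t)$ be the number of $z\in\omega$ that have $h(z)\in I$ and are alive at time $t$. Then $\E N(I,t)=\lambda\alpha|I|p_t$.

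\begin{lemma}\label{lem:visits}
Write $N=N(I,t)$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $t\geq4$ and $I\subset[t/2,5t/4]$, then $\E[N(N-1)]\leq CG(t)$.
\item Let $f(\omega)\in[0,1]$ depend only on the meteors starting within distance $R\geq1$ of the origin. If $I\subset(R+1,\infty)$ and $0<\eta<1$, then
$$|\E[Nf]-\E N\,\E f|\leq\eta\,\E N+C|I|e^{-c\eta^2|I|/R}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A meteor with $h(z)\in I$ has $t/4\leq|x|\leq3t/2$. Given $x$, its possible velocities have $\sigma$-measure at most $Ct^{1-d}$. If $z$ and $z'$ are both alive at time $t$ in $\omega+z+z'$, then both lie in $F_t(\omega)$. So \eqref{eq:pair} gives
$$\E[N(N-1)]\leq Ct^{2-2d}\iint_{|x|,|x'|\leq3t/2}g_t(|x-x'|)\,dx\,dx'\leq CG(t).$$

(ii) Write a meteor with $h(z)=s\in I$ as $(\xi-sv,v)$, where $|\xi|=1/2$. In these coordinates $\mu=ds\,\pi(d\xi,dv)$ for a measure $\pi$ of total mass $\lambda\alpha$. Adding such a meteor does not change $f$. Let $f_{sv}$ be $f$ evaluated at the translate of $\omega$ by $-sv$. The Mecke formula and translation invariance give
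$$\E[Nf]=\int\E\Big[\one\{(\xi,v)\in F_t\}\int_If_{sv}\,ds\Big]\pi(d\xi,dv).$$
The variable $f_{sv}$ depends only on the meteors starting within distance $R$ of $sv$. We may assume $|I|\geq4R$, since otherwise the claim is trivial. Cut $I$ into equal pieces with length in $(2R,4R]$. The integrals over the odd pieces are independent, and so are those over the even pieces. By Hoeffding's inequality, $|I|^{-1}\int_If_{sv}\,ds$ is within $\eta$ of $\E f$ except with probability $Ce^{-c\eta^2|I|/R}$. Substitute this into the display.
\end{proof}

\subsection{Site recurrence}
We now combine many scales. Put
$$M=40a,\qquad t_k=M^k,\qquad u_k=t_kq_{t_k},\qquad N_k=N([t_k/2,t_k],t_k).$$
Every meteor counted by $N_k$ is a visitor. Since $p$ is nonincreasing, Proposition~\ref{prop:infinite} gives $\sum u_k=\infty$.

\begin{prop}\label{prop:second}
Let $d\geq2$. There are constants $c,C_0>0$ and pairs of integers $(m,n)$, with $m$ arbitrarily large, for which $W=\sum_{4m<k\leq n}u_kN_k$ satisfies
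$$\E W\geq cm^{-3}\qquad\text{and}\qquad\E W^2\leq C_0(\E W)^2.$$
\end{prop}

\begin{proof}
We first show that for $k\geq1$ and $t\in[t_k,t_{k+1}]$,
\begin{equation}\label{eq:G}
G(t)\leq C\Big(M^{-k}+\sum_{k/4<j\leq k}u_j^2\Big).
\end{equation}
As $d\geq2$, we have $G(t)\leq C\int_0^{3t}rg_t(r)\,dr$. Let $j_0=\lfloor k/4\rfloor+1$. The range $r\leq5at_{j_0}$ contributes at most
$$Ct_k^{1/2}q_{t_k}=CM^{-k/2}u_k\leq C(M^{-k}+u_k^2).$$
For $j_0\leq j\leq k$, the range $5at_j\leq r\leq5at_{j+1}$ contributes at most $Cu_j^2$. This proves \eqref{eq:G}.

Next let $1\leq j<k$, and let $z,z'$ have $h(z)\in[t_j/2,t_j]$ and $h(z')\in[t_k/2,t_k]$. Then
$$|x-x'|\geq t_k/2-t_{k-1}-1>a(2+t_j+t_{k-1}).$$
If in $\omega+z+z'$ the two meteors are alive at times $t_j$ and $t_k$ respectively, then the independent events $A_{t_j}(z)$ and $A_{t_{k-1}}(z')$ both occur. Hence
\begin{equation}\label{eq:cross}
\E[N_jN_k]\leq Ct_jt_kq_{t_j}q_{t_{k-1}}\leq Cu_ju_{k-1}.
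\end{equation}

Write $U(m,n)=\sum_{m<k\leq n}u_k^2$ and $U=U(4m,n)$. Since $\E N_k=\frac{\lambda\alpha}2(u_k-t_ke^{-t_k})$,
$$\E W\geq cU-CM^{-m}.$$
Expand $\E W^2$. Bound the diagonal terms by Lemma~\ref{lem:visits}(i) and \eqref{eq:G}. Bound the others by \eqref{eq:cross} and $\sum_{4m<k\le n}u_ku_{k-1}\leq U(m,n)$. The result is
$$\E W^2\leq CU\Big(\max_{4m<k\leq n}u_k+M^{-m}+U(m,n)\Big).$$
It therefore suffices to find pairs $(m,n)$, with $m$ arbitrarily large, such that
\begin{equation}\label{eq:want}
U\geq cm^{-3},\qquad U(m,n)\leq CU,\qquad\max_{4m<k\leq n}u_k\leq CU.
\end{equation}

\emph{Case 1: $\sum u_k^2=\infty$.} Given $m$, take $n$ so large that $U\geq\max\{1,U(m,4m)\}$. Then $U(m,n)\leq2U$, and $u_k\leq\sqrt U\leq U$ for $4m<k\leq n$.

\emph{Case 2: $\sum u_k^2<\infty$.} Put $U_m=U(m,\infty)$. In this case $p_t\to0$. Integrating $-p_t'\leq CG(t)/t^2$ over $[t_k,\infty)$ and using \eqref{eq:G} gives
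\begin{equation}\label{eq:smallu}
u_k\leq C(M^{-m}+U_m)\qquad\text{for all }k>4m.
\end{equation}
The sequence $e_i=64^iU_{4^i}$ is unbounded. Otherwise Cauchy--Schwarz would give $\sum_{4^i<k\leq4^{i+1}}u_k\leq C4^{-i}$, contradicting $\sum u_k=\infty$. So $e_{i+1}\geq\max\{1,e_i\}$ for infinitely many $i$. With $m=4^i$, this says that $U_{4m}\geq(4m)^{-3}$ and $U_m\leq64U_{4m}$. Choose $n$ with $U\geq U_{4m}/2$. The first two parts of \eqref{eq:want} then hold, and the third follows from \eqref{eq:smallu}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Let $d\geq2$, and suppose that with positive probability there are only finitely many visitors. Removing them and their partners leaves a configuration with no visitors. By Lemma~\ref{lem:delete}, the event $B$ that there are no visitors has positive probability.

Fix $\eta\in(0,1)$. Choose an event $B'$ with $\P(B\triangle B')\leq\eta$ that depends only on the meteors starting within some distance $R\ge1$ of the origin. Take $W$ from Proposition~\ref{prop:second} and let $m\to\infty$. By Lemma~\ref{lem:visits}(ii), and because $u_k\leq2t_k$ and $\E W\geq cm^{-3}$,
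$$\E[W\one_{B'}]\geq(\P(B')-\eta)\E W-C\sum_{k>4m}t_k^2e^{-c\eta^2t_k/R}\geq(\P(B)-2\eta-o(1))\E W.$$
On the other hand $W=0$ on $B$, so Cauchy--Schwarz gives
$$\E[W\one_{B'}]=\E[W\one_{B'\setminus B}]\leq\sqrt{C_0\eta}\;\E W.$$
Thus $\P(B)\leq2\eta+\sqrt{C_0\eta}$ for every $\eta$, a contradiction.

Now let $d=1$. The set of meteors alive at time $0$ is determined by the positions alone, and it is infinite on both sides of the origin. These meteors are disjoint and have independent uniform velocities $\pm1$. Right-movers and left-movers annihilate in the way that opening and closing brackets are matched. A simple random walk has infinitely many strict descending ladder times. So infinitely many left-movers starting in $(0,\infty)$ are not matched within $(0,\infty)$. Likewise, infinitely many right-movers starting in $(-\infty,0)$ are not matched within $(-\infty,0)$. The $k$th meteor of the first kind annihilates the $k$th of the second kind. Together they sweep the whole interval between their starting points, so one of them is a visitor.
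\end{proof}

\section{Density decay above two dimensions}\label{sec:density}

Throughout this section $d\geq3$.

\subsection{Adding one meteor}
Write $\nabla_yf(\omega)=f(\omega+y)-f(\omega)$. We use the following covariance identity \cite[Theorem 20.2]{LP}. If $f_1,f_2\in L^2(\P)$ and $\nabla f_1,\nabla f_2\in L^2(\P\otimes\mu)$, then
\begin{equation}\label{eq:cov}
\Cov(f_1,f_2)=\int_0^1\!\!\int\E\big[\nabla_yf_1(\omega)\,\nabla_yf_2(\omega_u)\big]\,\mu(dy)\,du.
\end{equation}
Here $\omega_u$ is obtained by keeping each point of $\omega$ with probability $u$ and adding an independent Poisson process of intensity $(1-u)\mu$. It has the same law as $\omega$.

We also use mass transport. If $f(z,z')\geq0$ is invariant under isometries of $\R^d$ acting on both meteors, then for every $z$,
\begin{equation}\label{eq:mtp}
\int f(z,z')\,\mu(dz')=\int f(z',z)\,\mu(dz').
\end{equation}
Indeed, neither side depends on $z$. So we may set $x=0$ and average over $v$, and then the two sides agree by translation invariance.

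\begin{lemma}\label{lem:relay}
Fix $y$ and $t\geq0$. Almost surely, at each time exactly one meteor is alive in one of the systems $\omega$, $\omega+y$ and not in the other. The meteors $y=y_0,y_1,\dots,y_n$ that successively play this role up to time $t$ form an increasing $t$-chain. Moreover, for every $z$,
\begin{equation}\label{eq:influence}
\int\E\big|\nabla_y\one\{z\in F_t\}\big|\,\mu(dy)\leq1.
\end{equation}
\end{lemma}

\begin{proof}
For the first two claims it is enough to consider finite systems. Suppose the two sets of living meteors differ only in $y_i$. A contact has the same effect in both systems unless it is between $y_i$ and a living meteor $y_{i+1}$. After such a contact $y_i$ is dead in both systems, and $y_{i+1}$ is alive in exactly one.

By the Mecke formula, the integral of $\E|\nabla_y\one\{z\in F_t\}|$ over $z$ is the expected number of meteors of $\omega$ whose status at time $t$ is changed by adding $y$. This is at most $1$, and \eqref{eq:mtp} gives \eqref{eq:influence}.
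\end{proof}

We call this chain the \emph{relay} of $y$. Its $i$th \emph{leg} is the motion of $y_i$ during $[r_i,r_{i+1}]$, where $r_0=0$, $r_{n+1}=t$ and $r_i=\max\{0,\tau(y_{i-1},y_i)\}$ for $1\leq i\leq n$. By \eqref{eq:free},
\begin{equation}\label{eq:touch}
\text{each }z'\in F_t(\omega)\triangle F_t(\omega+y)\text{ comes within distance $1$ of some $y_i$ during its leg.}
\end{equation}

\subsection{A first covariance bound}
Fix $\delta\in(0,1/1000]$. Constants may now depend on $\delta$, and $t$ is large. Put
$$s=t^{1-\delta},\qquad\theta=t^{-\delta},\qquad\ell=s\theta=t^{1-2\delta},\qquad\varrho=\ell^{1-d}.$$
Fix $z=(0,v)$, and consider the incoming meteors
$$K=\{z'\colon t+s<\tau(z,z')\leq t+2s,\ |v-v'|>\theta\}.$$
They start within distance $3t$ of the origin, and $\mu(K)=\lambda\kappa s(1-O(\theta^d))$. Define
$$Y=\mu(K\cap F_t),\qquad\Phi=\sup_{t'\geq0}\big|\Cov(\one\{z\in F_{t'}\},Y)\big|,\qquad\Gamma=\int_K\P(z,z'\in F_{\tau(z,z')})\,\mu(dz').$$
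By \eqref{eq:rate}, $\Gamma$ is the part of $p_{t+s}-p_{t+2s}$ due to collisions at relative speed above $\theta$.

\begin{lemma}\label{lem:sandwich}
$\mu(K)\,p_t(2p_{t+2s}-p_t)-3\Phi\leq\Gamma\leq\mu(K)\,p_t^2+\Phi.$
\end{lemma}

\begin{proof}
Let $\chi$ and $\chi'$ be the indicators of $F_t$ and $F_{t+2s}$. The integrand of $\Gamma$ lies between $\E[\chi'(z)\chi'(z')]$ and $\E[\chi(z)\chi(z')]$. The upper bound follows at once. Since $\chi'\leq\chi$,
$$\chi'(z)\chi'(z')\geq\chi'(z)\chi(z')+\chi(z)\chi'(z')-\chi(z)\chi(z').$$
Take expectations and integrate over $K$. The conditions defining $K$ are symmetric in $z$ and $z'$, so by \eqref{eq:mtp} the first two terms on the right give the same value. Thus $\Gamma\geq2\E[\chi'(z)Y]-\E[\chi(z)Y]$, and the lower bound follows.
\end{proof}

Up to time $t$, the position of a member of $K$ nearly determines its velocity. This keeps $K$ thinly spread in space. For a meteor $y$ and an interval $J\subset[0,t]$, let $K(y,J)$ be the set of $z'\in K$ with $|z'(r)-y(r)|\leq3$ for some $r\in J$.

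\begin{lemma}\label{lem:geom}
Let $r\in[0,t]$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $z',z''\in K$, then $|v'-v''|\leq C(1+|z'(r)-z''(r)|)/\ell$.
\item For Borel $B\subset\R^d$, we have $\mu\{z'\in K\colon z'(r)\in B\}\leq C\varrho\,\mathrm{vol}(B)$.
\item For $w>0$, we have $\mu\{z'\in K(y,J)\colon|v'-v_y|\leq w\}\leq C\varrho(1+w|J|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $(\tau(z,z')-r)(v'-v)$ has length at least $\ell$ and is at distance $1$ from $z(r)-z'(r)$. The same holds for $z''$. So the unit vectors $e',e''$ in the directions of $v'-v$ and $v''-v$ satisfy
$$|e'-e''|\leq2(2+|z'(r)-z''(r)|)/\ell.$$
Since $|v'|=|v|$, we have $v'=v-2(v\cdot e')e'$, and likewise for $v''$. This proves (i).

By (i), the members of $K$ with a given position at time $r$ have velocities in a set of diameter $C/\ell$. Free motion preserves $\mu$, so (ii) follows.

For (iii), cut $J$ into at most $1+w|J|$ pieces of length at most $1/w$. Each $z'$ in question is within distance $4$ of $y$ at the start of some piece. Now apply (ii).
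\end{proof}

Call an event \emph{rare} if its probability is $O(t^{-n})$ for every $n$, uniformly in any other parameters.

\begin{lemma}\label{lem:transfer}
Suppose that $\{|\nabla_yY|>\Delta\}$ is rare, uniformly over $|x_y|\leq t^2$, where $\Delta=\Delta(t)\geq0$. Then $\Phi\leq\Delta+Ct^{-2}$. The hypothesis holds with $\Delta=C\varrho t$.
\end{lemma}

\begin{proof}
We have $|\nabla_yY|\leq\mu(K)\leq Ct$, and $\int\E|\nabla_yY|\,\mu(dy)\leq\mu(K)$ by \eqref{eq:influence}. So \eqref{eq:cov} applies. Together with \eqref{eq:influence}, it gives
$$\Phi\leq\Delta+Ct\int\P(|\nabla_yY|>\Delta)\,\mu(dy).$$
The region $|x_y|\leq t^2$ contributes $O(t^{-3})$ to the integral, by hypothesis. If $|x_y|>t^2$ and $\nabla_yY\neq0$, then \eqref{eq:touch} forces the relay to have length at least $|x_y|-8t\geq|x_y|/2$. By \eqref{eq:chain} this has probability at most $e^{-|x_y|/2}$, so this region also contributes $O(t^{-3})$.

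Outside a rare event the relay has at most $k_t\leq Ct$ legs, whose durations add up to $t$. Then \eqref{eq:touch} and Lemma~\ref{lem:geom}(iii) with $w=2$ give $|\nabla_yY|\leq C\varrho t$.
\end{proof}

This already gives an upper bound with the right exponent.

\begin{prop}\label{prop:upper}
For every $\eta>0$ there is $C_\eta$ such that $q_t\leq C_\eta(1+t)^{-1+\eta}$ for all $t\ge0$.
\end{prop}

\begin{proof}
Since $d\geq3$, Lemma~\ref{lem:transfer} gives $\Phi\leq Ct^{-1+4\delta}$. We claim that for large $t$,
\begin{equation}\label{eq:step}
p_{t+2s}\leq\max\{\tfrac34p_t,\ t^{-1+3\delta}\}.
\end{equation}
If not, then $2p_{t+2s}-p_t\geq p_t/2$ and $sp_t^2\geq t^{-1+5\delta}$. Lemma~\ref{lem:sandwich} then gives
$$p_t\geq\Gamma\geq csp_t^2\geq ct^{2\delta}p_t,$$
which is impossible for large $t$. We can apply \eqref{eq:step} at least $ct^\delta$ times in succession between times $t/2$ and $t$. Hence $p_t\leq Ct^{-1+3\delta}$, and $\delta$ can be taken arbitrarily small.
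\end{proof}

\begin{remark}
Lemmas~\ref{lem:relay}--\ref{lem:transfer} also hold for $d=2$, where they give $\Phi\leq Ct^{2\delta}$. The same proof, with $t^{-1/2+2\delta}$ in \eqref{eq:step}, shows that $p_t\leq t^{-1/2+o(1)}$ in the plane.
\end{remark}

\subsection{A sharper covariance bound}
From now on $\delta=1/1000$. To identify the constant we need $\Phi$ to be much smaller than $st^{-2}=t^{-1-\delta}$. The bound $C\varrho t$ just misses this when $d=3$. The gain comes from the fact that most members of $K$ that reach a relay were destroyed long before.

We need a simple concentration bound. Tile $\R^d$ by cubes $Q$ of side $T\geq1$. Suppose $X_Q\in[0,\Lambda]$ depends only on the meteors starting within distance $2aT$ of $Q$. Then for $u\geq0$,
\begin{equation}\label{eq:chernoff}
\P\Big(\sum_QX_Q>2\sum_Q\E X_Q+C\Lambda u\Big)\leq Ce^{-u}.
\end{equation}
To see this, split the cubes into a bounded number of classes within which the $X_Q$ are independent. In each class use $\E e^{X_Q/\Lambda}\leq e^{2\E X_Q/\Lambda}$ and Markov's inequality.

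\begin{prop}\label{prop:cov}
$\Phi\leq Ct^{-1-2\delta}$.
\end{prop}

\begin{proof}
If $d\geq4$ then $\varrho t\leq t^{-2+6\delta}$, and Lemma~\ref{lem:transfer} suffices. Let $d=3$, so that $\varrho=t^{-2+4\delta}$. Put $L=t^{1/20}$ and $T=t^{1/40}$, and call the intervals $[iL,(i+1)L]\cap[0,t]$ \emph{blocks}. We use Proposition~\ref{prop:upper} only in the form $q_r\leq Cr^{-1/2}$.

\emph{Step 1: a straight segment meets few survivors.} We show that outside a rare event, for all meteors $y$ and all blocks $J$ simultaneously,
\begin{equation}\label{eq:segment}
\mu\{z'\in K\colon A_T(z')\text{ occurs and }|z'(r)-y(r)|\leq1\text{ for some }r\in J\}\leq C\varrho Lt^{-1/80}.
\end{equation}
First fix $y$ and $J$. For each cube $Q$ of side $T$, let
$$X_Q=\mu\{z'\in K(y,J)\colon x'\in Q\text{ and }A_T(z')\text{ occurs}\}.$$
By Lemma~\ref{lem:geom}(iii), $\sum_Q\E X_Q\leq C\varrho Lq_T\leq C\varrho Lt^{-1/80}$.

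To bound a single $X_Q$, pick $z''\in K$ starting in $Q$ (if there is none, $X_Q=0$), and put $w=|v''-v_y|$. By Lemma~\ref{lem:geom}(i), every $z'\in K$ starting in $Q$ has $|v'-v''|\leq CT/\ell$. It therefore stays within distance $CTt^{2\delta}$ of $z''$ up to time $t$. So these meteors can be within distance $3$ of $y$ only during a common subinterval $J'\subset J$ with $w|J'|\leq CTt^{2\delta}$. Lemma~\ref{lem:geom}(iii) now gives
$$X_Q\leq C\varrho\big(1+(w+CT/\ell)|J'|\big)\leq C\varrho Tt^{2\delta}.$$
Apply \eqref{eq:chernoff} with $u=t^\delta$. Since $Tt^{3\delta}\leq Lt^{-1/80}$, we get $\sum_QX_Q\leq C\varrho Lt^{-1/80}$ outside a rare event.

Only meteors $y$ with $|x_y|\leq6t$ matter in \eqref{eq:segment}. There is a fixed set of $Ct^5$ meteors such that each such $y$ stays within distance $2$ of one of them throughout $[0,t]$. A union bound over this set and over the blocks proves \eqref{eq:segment}.

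\emph{Step 2: small balls contain few living meteors.} Let $r\geq t^{1/2}$ be the start of a block, and let $B$ be a ball of radius $4L$. We show that outside a rare event, at most $t^\delta$ meteors of $\omega$ are alive with center in $B$ at time $r$.

Use cubes $Q$ of side $T'=L^6\leq r$. Let $X_Q$ count the $z'\in\omega$ such that $x'\in Q$, $z'(r)\in B$, and $A_{T'}(z')$ holds for $\omega$ with $z'$ removed. Every meteor in question is counted by some $X_Q$, and $\sum_Q\E X_Q\leq CL^3q_{T'}\leq C$. Each $X_Q$ is bounded by a Poisson variable of mean
$$\mu\{z'\colon x'\in Q,\ z'(r)\in B\}\leq CL^3(T'/r)^2\leq C,$$
and at most $Ct^3$ cubes can contribute. So outside a rare event all $X_Q$ are at most $t^{\delta/3}$. Now apply \eqref{eq:chernoff} to $\min\{X_Q,t^{\delta/3}\}$ with $u=t^{\delta/3}$.

By a union bound, the conclusion holds simultaneously for all such $r$ and all such balls centered at points of $\mathbb Z^3$ within distance $2t^2$ of the origin.

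\emph{Step 3: summing along the relay.} Fix $y$ with $|x_y|\leq t^2$. Outside a rare event, the conclusions of Steps 1 and 2 hold, the relay of $y$ has at most $Ct$ legs, and at most $Ct^{1/2}$ legs begin by time $2t^{1/2}$. The last two statements follow from \eqref{eq:chain}.

We claim that a block starting at a time $r\geq t^{1/2}$ then meets fewer than $n=\lfloor t^\delta\rfloor+2$ legs. Otherwise, consider the first $n$ legs that meet it. Their meteors are distinct, and almost surely each is alive at time $r$ in $\omega$ or in $\omega+y$. By Lemma~\ref{lem:relay}, at least $n-1>t^\delta$ of them are alive in $\omega$. At time $r$ they all lie within distance $2L+n\leq3L$ of the first one, which is within distance $t^2+Ct$ of the origin. This contradicts Step 2.

Now let $z'\in K$ lie in $F_t(\omega)\triangle F_t(\omega+y)$. By Lemma~\ref{lem:local}(ii), either $|x'-x_y|\leq a(1+T)$ or $A_T(z')$ occurs. The first possibility accounts for measure at most $C\varrho T^3$, by Lemma~\ref{lem:geom}(ii). For the second we use \eqref{eq:touch}. We apply Lemma~\ref{lem:geom}(iii) to the relay up to time $2t^{1/2}$, and \eqref{eq:segment} to each leg in each block starting at or after $t^{1/2}$. Altogether,
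$$|\nabla_yY|\leq C\varrho\Big(T^3+t^{1/2}+\frac tL\cdot t^\delta\cdot Lt^{-1/80}\Big)\leq Ct^{-1+5\delta-1/80}\leq Ct^{-1-2\delta}.$$
Lemma~\ref{lem:transfer} completes the proof.
\end{proof}

\subsection{The rate equation}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Use Proposition~\ref{prop:upper} with $\eta=\delta/6$, so that $g_t(r)\leq Cr^{-2+2\eta}$. Since $d\geq3$, Lemma~\ref{lem:rate} gives $-p_t'\leq Ct^{-2+2\eta}$. Hence $p$ varies by $O(t^{-1-\delta+2\eta})$ on $[t,t+2s]$. By \eqref{eq:angle}, collisions at relative speed at most $\theta$ contribute $O(s\theta t^{-2+2\eta})$ to $p_{t+s}-p_{t+2s}$. Combining these estimates with Lemma~\ref{lem:sandwich} and Proposition~\ref{prop:cov} yields
$$p_{t+s}-p_{t+2s}=\lambda\kappa\int_{t+s}^{t+2s}p_r^2\,dr+O(st^{-2-\delta/2}).$$

The map $t\mapsto t+t^{1-\delta}$ is continuous, increasing and unbounded. So every half-line that starts far enough out can be tiled by intervals of the form $(t+s,t+2s]$. Sum over such a tiling. With $f(t)=\lambda\kappa p_t$ and $\gamma=\delta/4$, we obtain
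\begin{equation}\label{eq:integral}
f(t)=H(t)+O(t^{-1-2\gamma}),\qquad\text{where }H(t)=\int_t^\infty f(r)^2\,dr.
\end{equation}

By Proposition~\ref{prop:infinite}, $f$ is not integrable. So \eqref{eq:integral} shows that $H(t_0)>t_0^{-1-\gamma}$ for some arbitrarily large $t_0$. As long as $H(t)\geq t^{-1-\gamma}$, \eqref{eq:integral} gives
$$(1/H)'=f^2/H^2=1+O(t^{-\gamma}).$$
For large $t$ this is smaller than the derivative of $t^{1+\gamma}$. So if $t_0$ is large, the inequality $1/H(t)<t^{1+\gamma}$ persists for all $t\geq t_0$. Integrating gives $1/H(t)=t+O(t^{1-\gamma})$, and then \eqref{eq:integral} gives $f(t)=(1+O(t^{-\gamma}))/t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lln}]
Put $\zeta=\alpha/\kappa=1/(2^{d-1}m_d)$. By Theorem~\ref{thm:density},
$$\E V_t=O(1)+\lambda\alpha\int_0^tp_r\,dr=\zeta\log t+O(1).$$
The theorem also shows that $G(t)$ is bounded for $t\ge1$.

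Fix $\beta\in(1,5/4]$, and now let $N_k=N((\beta^k,\beta^{k+1}],\beta^k)$. Then $\E N_k\to\zeta(\beta-1)$, and $\E N_k^2\leq C$ by Lemma~\ref{lem:visits}(i). For $\Lambda\geq1$ put $X_k=\min\{N_k,\Lambda\}$, so that $\E[N_k-X_k]\leq C/\Lambda$. By \eqref{eq:chain}, outside an event of probability $C\beta^je^{-\beta^j}$, the variable $X_j$ equals its value $f_j$ in the system of meteors starting within distance $C\beta^j$ of the origin.

Let $\sqrt n\leq j$ and $j+\sqrt n\leq k<n$. Apply Lemma~\ref{lem:visits}(ii) to $N_k$ and $f_j/\Lambda$, with $\eta=1/n$. As $n\to\infty$, uniformly in such $j$ and $k$,
$$\E[X_jX_k]\leq\E[f_jN_k]+o(1)=\E X_j\,\E N_k+o(1).$$
So $\Cov(X_j,X_k)\leq C/\Lambda+o(1)$. The other $O(n^{3/2})$ pairs $j\leq k<n$ have bounded covariance. Letting $n\to\infty$ and then $\Lambda\to\infty$ shows that $n^{-1}\sum_{k<n}N_k\to\zeta(\beta-1)$ in $L^1$.

Finally, $\sum_{0\le k<n}N_k\geq V_{\beta^n}-V_1$, and the difference has mean $\zeta(\beta-1-\log\beta)n+o(n)$. Also $\E[V_t-V_{\beta^n}]=O(1)$ for $\beta^n\leq t\leq\beta^{n+1}$. Hence
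$$\limsup_{t\to\infty}\E\Big|\frac{V_t}{\log t}-\zeta\Big|\leq2\zeta\Big(\frac{\beta-1}{\log\beta}-1\Big).$$
Let $\beta\downarrow1$. For $d=3$ we have $m_3=4/3$, so $\zeta=3/16$.
\end{proof}

\begin{remark}\label{rem:conv}
The statement of the conjecture in \cite{BFGJK} does not specify how initial overlaps are resolved. Our results also hold if every meteor that overlaps another is removed at time $0$. In \eqref{eq:free} one then also requires that $z$ overlap no meteor of $\omega$ at the start. The radius in Lemma~\ref{lem:local} grows by $1$, and Proposition~\ref{prop:infinite} is argued on the event that $z$ overlaps nothing. Section~\ref{sec:rec} is otherwise unchanged. Adding $y$ now changes the set alive at time $0$ by a bounded number of meteors, because living meteors are disjoint. So in Section~\ref{sec:density} there are boundedly many relays in place of one, and \eqref{eq:touch} also allows $|x'-x_y|\leq1$. This affects only the constants in the error bounds.
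\end{remark}

\end{document}
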